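\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\ov}{\overline}
\newcommand{\gr}{\operatorname{gr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Pole-free real solutions of the $(p,q)$ string equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The string equation of type $(p,q)$ asks for two ordinary differential operators of coprime orders $p<q$ with $[P,Q]=i$. We determine all its formally self-adjoint solutions which have no pole on the real line. They correspond to Stokes structures with a hermitian form and a splitting into a nonnegative and a nonpositive part. It follows that such solutions exist, for all real values of the times, unless $p$ is even and $q\equiv-1$ or $p+1 \bmod 2p$, and that in these cases there are none. For $p=2$ the existence is due to Claeys and Vanlessen and to Claeys. The proofs use a vanishing lemma, a rescaling argument and the Weyl theory of $Q$.
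\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{2020 \emph{Mathematics Subject Classification.} 34M55, 34M40, 34M56, 37K10, 34B20.\\
Keywords: string equation, Painlev\'e I hierarchy, Stokes structure, Riemann--Hilbert problem.}}

\tableofcontents

\section{Introduction}\label{c1}

This paper is about the string equations of Douglas \cite{Do}, which describe the $(p,q)$ minimal models coupled to two-dimensional gravity. Fix coprime integers $2\le p<q$ and put $D=-i\,d/dx$. The unknowns are the coefficients of two differential operators
\begin{equation}\label{e:PQ}
Q=D^p+\sum_{j=2}^p u_j(x)D^{p-j},\qquad P=D^q+\sum_{j=1}^q v_j(x)D^{q-j},
\end{equation}
and the equation is $[P,Q]=i$. It has $p+q-1$ first integrals, the times. For $p=2$ one obtains the first Painlev\'e hierarchy. We call a solution \emph{real} if $P$ and $Q$ are formally self-adjoint, so that they formally satisfy Heisenberg's relation between two observables. Solutions of these equations tend to have movable poles. We call a solution \emph{global} if it is smooth on the whole real line.

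The question which string equations have global real solutions is as old as the equations. The first Painlev\'e equation, which is the type $(2,3)$, has none. For the type $(2,5)$ such a solution was found numerically by Br\'ezin, Marinari and Parisi \cite{BMP}. Moore \cite{Mo} studied the types $(2,q)$ as isomonodromic deformations and pointed out the role of $q \bmod 4$. The solution of type $(2,5)$ came up again in Dubrovin's conjecture on critical behaviour in Hamiltonian PDEs \cite{Du}. Its existence was proved by Claeys and Vanlessen \cite{CV}, and Claeys \cite{Cl} extended the proof to all types $(2,q)$ with $q\equiv1\bmod4$.

For $p\ge3$ most of the work concerns the type $(3,4)$, which belongs to the Ising model \cite{BDKS}\cite{CGM}. Its isomonodromic description and its relation to the two-matrix model are developed in \cite{Ha}\cite{DHL}. We know of no earlier proof, for any type with $p\ge3$, that global real solutions do or do not exist. Our first result decides this for all types.

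\begin{theorem}[theorem \ref{t:exist}]\label{t:A}
Fix real values of the times. The string equation of type $(p,q)$ has a global real solution with these times if and only if $p$ is odd, or $p$ is even and $q\not\equiv-1,\ p+1\bmod 2p$.
\end{theorem}

For example, the unitary type $(p,p+1)$ has global real solutions exactly if $p$ is odd. If $p+q$ is odd and the even times vanish, the solution can be chosen such that $i^pQ$ and $i^qP$, written in terms of $d/dx$, also have real coefficients (proposition \ref{p:sym}).

\medskip
Theorem \ref{t:A} is deduced from a description of all global real solutions by linear algebra. The linear system $Q\Psi=\lambda\Psi$, $P\Psi=-i\partial_\lambda\Psi$ has a solution space $V$ of dimension $p$. Growth along the rays of the $\lambda$-plane defines a circle of flags in $V$, the Stokes structure. The possible growth rates are indexed by the roots $k$ of $k^p=\lambda$. A \emph{polarization} (definition \ref{d:pol}) consists of a hermitian form on $V$ for which the flags of conjugate rays are orthogonal, and of a splitting $V=V_+\oplus V_-$ into a nonnegative and a nonpositive subspace. Over the upper half plane the splitting has to separate the roots with $\Im k>0$ from those with $\Im k<0$.

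\begin{theorem}[theorem \ref{t:main}]\label{t:B}
For any real values of the times, the global real solutions correspond bijectively to the isomorphism classes of Stokes structures which admit a polarization.
\end{theorem}

No condition at $x=\pm\infty$ is imposed here. We show that every global real solution satisfies $u_j=O(|x|^{j/(p+q-1)})$ (proposition \ref{p:growth}). The second set in theorem \ref{t:B} does not depend on the times, so a global real solution stays global under all real isomonodromic flows. For the Ising type the global real solutions form a family with three real parameters (proposition \ref{p:ising}).

\medskip
Chapters \ref{c2} and \ref{c3} set up the linear system and its Stokes structure. In chapter \ref{c4} we construct a global solution from a polarization. As in \cite{CV}\cite{Cl}, the central step is a vanishing lemma of the kind introduced by Zhou \cite{Zh}. The polarization tells us which function to integrate when $p>2$. The converse takes two chapters. In chapter \ref{c5} we bound the growth of a global solution by rescaling it, as in the doubling method \cite{PQS}. The limit would be a self-adjoint pair with $P^p=Q^q$, and we show that such a pair is trivial. In chapter \ref{c6} the bound is used to prove that the Weyl spaces of $Q$ at $\pm\infty$ do not depend on $\lambda$. They are the spaces $V_\pm$. Chapter \ref{c7} decides when polarizations exist, and chapter \ref{c8} treats the Ising case.

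\medskip\noindent
\textbf{Notations:} Throughout, $N=p+q$, $p_+=\lceil p/2\rceil$, $p_-=\lfloor p/2\rfloor$ and $\lambda=k^p$. The formal adjoint of an operator $B$ is $B^*$, and the dual of a vector space $V$ is $V^\vee$. Hermitian forms are linear in the first argument.

\section{String pairs and their Lax matrices}\label{c2}

This chapter collects formal properties of the string equation. They are standard in substance, compare \cite{Mo}\cite{Sc}. Since we will rescale solutions later, we include a parameter $\hbar$.

\begin{definition}
A string pair with parameter $\hbar\in\R$ is a pair of operators \eqref{e:PQ}, with smooth complex coefficients on an interval, such that $[P,Q]=i\hbar$. It is real if $P^*=P$ and $Q^*=Q$, and global if the interval is $\R$. If no parameter is mentioned, then $\hbar=1$.
\end{definition}

We give $D,u_j,v_j,\lambda,\hbar$ the weights $1,j,j,p,N$. Rescaling $x$ by a factor $\rho>0$ takes string pairs to string pairs and multiplies a quantity of weight $w$ by $\rho^{-w}$.

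If $Q\psi=\lambda\psi$, the vector $Y=(\psi,D\psi,\dots,D^{p-1}\psi)^{tr}$ satisfies $DY=LY$ with a companion matrix $L(x,\lambda)$. Division of the operators $D^aP$ by $Q-\lambda$ gives the \emph{Lax matrix} $A(x,\lambda)$ with $(D^aP\psi)_{0\le a<p}=AY$. Its entry $A_{ab}$ is a polynomial in $\lambda$ and has weight $q+a-b$. The coefficients of weight zero make up $\Lambda^q$, where $\Lambda$ is the companion matrix of $D^p-\lambda$. We denote by $\mathbf a(x)$ the tuple of the coefficients of positive weight. The string equation says that $P+i\hbar\partial_\lambda$ commutes with $Q-\lambda$. Hence
\begin{equation}\label{e:lax}
DA=[L,A]-i\hbar\,\partial_\lambda L ,
\end{equation}
and here $\partial_\lambda L$ is a constant matrix.

The equation $Q\psi=k^p\psi$ has a formal solution $\psi=e^{ikx}w$ with $w=1+w_1(x)k^{-1}+\cdots$. Indeed, it reads
\begin{equation}\label{e:w}
(k+D)^pw+\sum_j u_j(k+D)^{p-j}w=k^pw
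\end{equation}
and determines each $Dw_m$ from the preceding coefficients. Any solution of \eqref{e:w} in Laurent series in $k^{-1}$ is a multiple of $w$ by a series with constant coefficients. In particular
\begin{equation}\label{e:c}
(P+i\hbar\partial_\lambda)\psi=c(k)\psi,\qquad c(k)=k^q+\cdots\in\C((k^{-1})).
\end{equation}

\begin{lemma}\label{l:ode}
The functions $u_j$, $v_j$, the entries of $\mathbf a$, and all their derivatives are universal weighted homogeneous polynomials in $\mathbf a$ and $\hbar$. In particular they are real analytic.
\end{lemma}

\begin{proof}
Put $r_a=D^a\psi/\psi=k^a(1+\sum_{m\ge1}r_{a,m}k^{-m})$ for $0\le a<p$. By \eqref{e:c} the vector $r$ satisfies
\[
-i\hbar\,\partial_\lambda r=Ar-(Ar)_0\,r .
\]
The terms of relative order $k^{-m}$ give a linear system for the $r_{a,m}$. Its matrix is that of $\Lambda^q-1$, at $\lambda=1$, on $\C^p/\C(1,\dots,1)$. It is invertible because $p$ and $q$ are coprime. By induction $r_{a,m}$ is a polynomial of weight $m$ in $\mathbf a$ and $\hbar$.

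Fix $x$ and normalize $w$ by $w(x)=1$. Then $r$ determines $(D^aw)(x)$ for $a<p$. Since $D^pw=O(k^{-1})$, the coefficients of $k^{p-2},\dots,k^0$ in \eqref{e:w} express $u_2,\dots,u_p$ as polynomials in the $r_{a,m}$. Now \eqref{e:lax} is a polynomial differential equation of first order for $\mathbf a$. Finally, if $A_{0b}=\sum_nA_{0bn}\lambda^n$, then $P=\sum A_{0bn}D^bQ^n$.
\end{proof}

Let $\hbar=1$. We write $V$ for the space of solutions $\Psi(x,\lambda)$ of
\begin{equation}\label{e:sys}
Q\Psi=\lambda\Psi,\qquad P\Psi=-i\partial_\lambda\Psi .
\end{equation}
By \eqref{e:lax} it has dimension $p$, and its elements are entire in $\lambda$. By \eqref{e:c}, the product of $\psi$ with $\exp(i\int c\,d\lambda)$ is a formal solution of \eqref{e:sys}. It has the form
\begin{equation}\label{e:formal}
\widehat\Psi=k^{-(p-1)/2}e^{i\theta(k)}\bigl(1+O(k^{-1})\bigr),\qquad
\theta(k)=\frac pN k^N+\sum_{j=1}^{N-1}t_jk^j+xk .
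\end{equation}
To find the exponent $-(p-1)/2$, note that the Wronskian of the $p$ branches of $\widehat\Psi$ has the logarithmic derivative $i\operatorname{tr}A$, which contains no term $\lambda^{-1}$. The constants $t=(t_1,\dots,t_{N-1})$ are the \emph{times} of the pair.

For a differential operator $B$, the \emph{Lagrange form} $J_B$ is the unique sesquilinear differential expression with
\[
Bf\cdot\ov g-f\cdot\ov{B^*g}=D\,J_B(f,g).
\]
The definition gives the product rule
\begin{equation}\label{e:prod}
J_{BC}(f,g)=J_B(Cf,g)+J_C(f,B^*g).
\end{equation}
We abbreviate $J=J_Q$. Then
\begin{equation}\label{e:J}
J(f,g)=\sum_{a+b=p-1}D^af\cdot\ov{D^bg}+\sum_{a+b<p-1}c_{ab}\,D^af\cdot\ov{D^bg},
\end{equation}
where $c_{ab}$ has weight $p-1-a-b$. So $J$ is nondegenerate on jets of order $p-1$. If $Q^*=Q$, it is hermitian of signature $(p_+,p_-)$.

\begin{lemma}\label{l:adj}
The adjoint $(P^*,Q^*)$ of a string pair is a string pair with times $\ov t$. Let $V'$ be its solution space. Then
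\[
h(\Psi,\Phi)=J\bigl(\Psi(\cdot,\lambda),\Phi(\cdot,\ov\lambda)\bigr),\qquad \Psi\in V,\ \Phi\in V',
\]
does not depend on $x$ and $\lambda$, and it is a nondegenerate sesquilinear pairing.
\end{lemma}

\begin{proof}
We have $[P^*,Q^*]=[Q,P]^*=i$. Let $Qf=\lambda f$ and $Q^*g=\ov\lambda g$. Then $J(f,g)$ is constant in $x$. Since $J_{QP}=J_{PQ}$, the rule \eqref{e:prod} gives $J(Pf,g)=J(f,P^*g)$. With \eqref{e:sys} this says that $\partial_\lambda h=0$. The same computation applies to the formal solutions of the two pairs. If $\theta'$ is the phase of the adjoint pair, their pairing is
$\exp\bigl(i\theta(k)-i\ov{\theta'(\ov k)}\bigr)\,(p+O(k^{-1}))$. It can be constant only if the times are conjugate.
\end{proof}

In particular a real pair has real times, and $h$ is a hermitian form on $V$.

\section{Stokes structures and polarizations}\label{c3}

We recall the Stokes structure of \eqref{e:sys}, in the form of a family of flags, and introduce polarizations.

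A \emph{direction} is a point $\zeta\in S^1$, to be thought of as $\lambda/|\lambda|$. The \emph{sheets} over $\zeta$ are the roots $\kappa$ of $\kappa^p=\zeta$. They move continuously with $\zeta$. Put
\[
s(\kappa)=\Im\kappa^N .
\]
Along $k\in\R_{>0}\kappa$ we have $\log|e^{i\theta(k)}|=-\frac pN|k|^N(s(\kappa)+o(1))$. So a large value of $s$ means a small exponential. A direction is \emph{critical} if two of its sheets have the same value of $s$. The $p$ points $\kappa^N$ are distinct and lie on a circle. Hence at most two sheets share a value, and these two change their order when $\zeta$ passes the critical direction. We call $m$ a \emph{crossing step} at $\zeta$ if the $m$-th and the $(m+1)$-th largest values coincide. Two crossing steps are never adjacent.

\begin{definition}
A Stokes structure on a vector space $V$ of dimension $p$ is a locally constant family of complete flags $F_\bullet(\zeta)$, indexed by the noncritical directions, such that every direction has an adapted basis. Here a basis $(v_\kappa)$, indexed by the sheets over $\zeta$, is adapted at $\zeta$ if for all noncritical $\zeta'$ near $\zeta$ the space $F_m(\zeta')$ is spanned by the $v_\kappa$ of those $m$ sheets which have the largest values of $s$ at $\zeta'$.
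\end{definition}

At a critical direction the condition says that the flags on the two sides differ exactly in the crossing steps.

For a string pair, each direction $\zeta$ lies in an open sector on which $V$ has a basis $(\Psi_\kappa)$ asymptotic to the branches of $\widehat\Psi$. The expansions are locally uniform in $x$ and can be differentiated. This is the classical existence theorem for an integrable system whose leading term, in the variable $k$, has distinct eigenvalues \cite{Wa}\cite{JMU}. These bases are adapted to a Stokes structure on $V$, the Stokes structure of the pair. If $v\in F_m(\zeta)\setminus F_{m-1}(\zeta)$, we call the sheet with the $m$-th largest value of $s$ the \emph{leading sheet} of $v$.

Since $s(\ov\kappa)=-s(\kappa)$, the pairing of lemma \ref{l:adj} between $F_{p-m}(\zeta)\subset V$ and $F_m(\ov\zeta)\subset V'$ tends to zero along the ray. It is constant, so
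\begin{equation}\label{e:perp}
F_m(\ov\zeta)=F_{p-m}(\zeta)^\perp .
\end{equation}

For $\Im\zeta>0$ we call a sheet \emph{upper} if $\Im\kappa>0$ and \emph{lower} if $\Im\kappa<0$. There are $p_+$ upper and $p_-$ lower sheets. We extend these labels by continuity to $\zeta=\pm1$.

\begin{definition}\label{d:pol}
A polarization of a Stokes structure on $V$ consists of a nondegenerate hermitian form $h$ and a decomposition $V=V_+\oplus V_-$ with the following properties.
\begin{enumerate}
\item[(P1)] The relation \eqref{e:perp} holds for all noncritical $\zeta$.
\item[(P2)] Each noncritical $\zeta$ with $\Im\zeta>0$ has an adapted basis such that $v_\kappa\in V_+$ for the upper and $v_\kappa\in V_-$ for the lower sheets.
\item[(P3)] The form $h$ is positive semidefinite on $V_+$ and negative semidefinite on $V_-$.
\end{enumerate}
\end{definition}

The real directions need some attention. Over $\zeta=\pm1$ we have $s(\kappa)=0$ only for real $\kappa$, because $p$ and $N$ are coprime. If $\kappa\ne\kappa'$ have the same value of $s$, then $(\kappa\kappa')^N=-1$ and $(\kappa\kappa')^p=1$. This forces $p$ to be even and $\kappa'=-\ov\kappa$. So two sheets which cross over $\pm1$ have the same label, except for the sheets $1$ and $-1$ when $p$ is even and $\zeta=1$.

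\begin{lemma}\label{l:pol}
Consider a polarized Stokes structure.
\begin{enumerate}
\item Every $\zeta$ with $\Im\zeta\ge0$ has an adapted basis as in (P2), with one exception: for $p$ even and $\zeta=1$ we only get $v_{-1}\in V_-+\C v_1$.
\item The subspace $V_+$ is not isotropic.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a basis as in (P2) at a nearby $\zeta'$ with $\Im\zeta'>0$. Suppose that $\kappa$ and $\kappa'$ cross at $\zeta$ and that $s(\kappa)>s(\kappa')$ at $\zeta'$. To make the basis adapted at $\zeta$, one has to add a multiple of $v_\kappa$ to $v_{\kappa'}$. This does no harm if the labels agree. If they differ and $\Im\zeta>0$, then (P2) on the other side of $\zeta$ shows that the multiple is zero. The only remaining case is $\kappa=1$, $\kappa'=-1$. This proves the first part.

For odd $p$ the second part follows from $\dim V_+>p/2$. For even $p$, the step $m=p/2$ is a crossing step at $\zeta=1$. Let $\zeta'$ lie just above $1$. By (P1) we have $F_{m+1}(\zeta')=F_{m-1}(\zeta')^\perp$, whereas $F_m(\zeta')=F_{m-1}(\zeta')+\C v_1$ differs from its orthogonal $F_m(\ov{\zeta'})$. Thus $h(v_1,v_1)\neq0$.
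\end{proof}

\begin{theorem}\label{t:main}
Let $t\in\R^{N-1}$. Taking the Stokes structure is a bijection from the set of global real string pairs with times $t$ to the set of isomorphism classes of Stokes structures which admit a polarization. For a fixed class, the coefficients of the pair are real analytic on $\{(x,t)\}=\R^N$.
\end{theorem}

The proof is given in the next three chapters.

\section{From polarizations to global solutions}\label{c4}

We fix a Stokes structure on a space $V$. We first translate the inverse problem into a question about a vector bundle on $\PP^1$. The space of symbols which appears is the point of the Sato Grassmannian used in \cite{Sc}.

Let $\gr_\kappa$ be the line spanned by $v_\kappa$ modulo the $v_{\kappa'}$ with $s(\kappa')>s(\kappa)$. It does not depend on the adapted basis, and these lines form a local system of rank one on the circle of sheets. One turn of $\zeta$ permutes the sheets cyclically and acts trivially on $\det V$. So the monodromy of $\gr$ is $(-1)^{p-1}$, like that of $k^{-(p-1)/2}$. We fix a nonzero multivalued flat section of $\gr$, and we use adapted bases which represent it.

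Let $\theta$ be given by \eqref{e:formal}, with $(x,t)\in\C^N$. A holomorphic function $f$ on $\{|\lambda|\gg0\}$ with values in $V^\vee$ has the \emph{symbol} $\varphi\in\C((k^{-1}))$ if, for every $\kappa$,
\begin{equation}\label{e:symbol}
f(\lambda)(v_\kappa)\sim k^{-(p-1)/2}e^{i\theta(k)}\varphi(k)
\end{equation}
in a sector around the ray $\R_{>0}\kappa$.

\begin{lemma}\label{l:bundle}
A function with symbol zero vanishes. Suppose that at some $(x,t)$ no nonzero entire function has a symbol in $k^{-1}\C[[k^{-1}]]$. Then the same holds nearby, there is a unique entire function with symbol $1+O(k^{-1})$, and it depends holomorphically on $(x,t)$, with locally uniform expansions.
\end{lemma}

\begin{proof}
Cover a neighbourhood of $\infty$ by finitely many sectors $S_\beta$ with adapted bases, such that only consecutive sectors overlap and the overlaps avoid the critical directions. Define isomorphisms $Y_\beta(\lambda):V\to\C^p$ by
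\[
Y_\beta(v_\kappa)=k^{-(p-1)/2}e^{i\theta(k)}\,(k^{-1},\dots,k^{-p})^{tr}.
\]
On the overlaps $Y_\beta Y_{\beta'}^{-1}-1$ is exponentially small. By the theorem of Malgrange and Sibuya with parameters \cite[ch.~6]{Si}\cite{Ma}\cite[II.6]{Sa}, such a cocycle can be written as $G_\beta^{-1}G_{\beta'}$, locally in $(x,t)$. The $G_\beta$ are holomorphic and have a common expansion $1+O(\lambda^{-1})$ in powers of $\lambda^{-1}$. So the $G_\beta Y_\beta$ glue to a function $Y$ on $\{|\lambda|\gg0\}$.

The symbols of the rows of $Y$ form a basis of $k^{-1}\C[[k^{-1}]]$ over $\C[[\lambda^{-1}]]$. If $f$ has a symbol, then $fY^{-1}$ has polynomial growth and is therefore meromorphic at $\infty$. This proves the first claim.

Use the rows of $Y$ as a frame at $\infty$ to extend the trivial bundle with fibre $V^\vee$ to a bundle $\cE$ on $\PP^1$. Its sections are the entire functions with symbol in $k^{-1}\C[[k^{-1}]]$. Up to a unit at $\infty$, the determinant of $Y$ is $\lambda^{-p}\exp(i\sum_{k^p=\lambda}\theta(k))$, and the exponential is an entire function without zeros. So $\cE$ has degree $-p$. If it has no sections, then $\cE\cong\cO(-1)^p$ and $\cE\otimes\cO(\infty)$ is trivial. Triviality is an open condition, and the sections of a family of trivial bundles depend holomorphically on the parameter \cite[I.5]{Sa}. The fibre of $\cE\otimes\cO(\infty)$ at $\infty$ is $k^{p-1}\C[[k^{-1}]]/k^{-1}\C[[k^{-1}]]$, and we take the section with value $1$.
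\end{proof}

The next lemma is the place where the polarization is used.

\begin{lemma}[Vanishing]\label{l:van}
Let the Stokes structure be polarized, and let $x$ and $t$ be real. Then an entire function $f$ with symbol $\varphi\in k^{-1}\C[[k^{-1}]]$ is zero.
\end{lemma}

\begin{proof}
Let $h^\vee$ be the hermitian form on $V^\vee$ dual to $h$. If $(v_\kappa)$ is a basis and $(v_\kappa^\sharp)$ is its $h$-dual basis, then $h^\vee(\xi,\eta)=\sum_\kappa\xi(v_\kappa)\ov{\eta(v^\sharp_\kappa)}$. Let $\varepsilon$ be the endomorphism of $V$ which is $\pm1$ on $V_\pm$. We consider the entire function
\[
H(\lambda)=h^\vee\bigl(f(\lambda)\circ\varepsilon,\ f(\ov\lambda)\bigr).
\]

\textbf{(I) Decay.} Let $\Im\zeta\ge0$ and choose $(v_\kappa)$ as in lemma \ref{l:pol}. We claim that
\[
|f(\lambda)(\varepsilon v_\kappa)|\le C|k|^{-(p+1)/2}|e^{i\theta(k)}|
\]
for $\lambda$ in a sector around $\zeta$ with $\Im\lambda\ge0$, and $k$ on the sheet $\kappa$. If $\varepsilon v_\kappa=\pm v_\kappa$, this is \eqref{e:symbol}. In the exceptional case $\varepsilon v_{-1}$ also involves $v_1$. There $N$ is odd, so $\Re\theta'>0$ far out in thin sectors around both ends of the real axis. As $\theta$ is real on that axis, we get $\Im\theta(k)\ge0\ge\Im\theta(-k)$ for $k$ on the sheet $1$. So the claim holds in this case too.

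By (P1), the basis $(v^\sharp_\kappa)$ is adapted at $\ov\zeta$, with $v^\sharp_\kappa$ attached to $\ov\kappa$. Hence $|f(\ov\lambda)(v_\kappa^\sharp)|\le C|k|^{-(p+1)/2}|e^{i\theta(\ov k)}|$. The moduli of the two exponentials are inverse to each other. Therefore $H=O(|\lambda|^{-1-1/p})$ on the closed upper half plane, and
\begin{equation}\label{e:int}
\int_\R H(\lambda)\,d\lambda=0 .
\end{equation}

\textbf{(II) Positivity.} By (P3), $h$ has signature $(p_+,p_-)$, and $V_+$ and $V_-$ are maximal among the nonnegative and the nonpositive subspaces. It follows that $V_-^\perp$ is nonnegative and $V_+^\perp$ is nonpositive. They are not both isotropic, for this would give $V_+=V_+^\perp$, against lemma \ref{l:pol}. Write $\xi\in V^\vee$ as $\xi_++\xi_-$, where $\xi_\pm$ vanishes on $V_\mp$. Then
\[
\Re\,h^\vee(\xi\circ\varepsilon,\xi)=h^\vee(\xi_+,\xi_+)-h^\vee(\xi_-,\xi_-)
\]
is a positive semidefinite hermitian form on $V^\vee$, and it is not zero. So it is bounded below by $|\xi(v)|^2$ for some $v\ne0$.

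By \eqref{e:int}, $f(\lambda)(v)$ vanishes on $\R$ and hence on $\C$. Along a noncritical ray it is asymptotic to a nonzero multiple of the right hand side of \eqref{e:symbol} on the leading sheet of $v$. Thus $\varphi=0$, and $f=0$ by lemma \ref{l:bundle}.
\end{proof}

\begin{proposition}\label{p:construct}
Let a polarized Stokes structure and $t\in\R^{N-1}$ be given. There is exactly one global string pair with these data. It is real, and its coefficients are real analytic in $(x,t)\in\R^N$.
\end{proposition}

\begin{proof}
By the last two lemmas there is, for all real $(x,t)$, a unique entire $f$ with symbol $1+O(k^{-1})$. It is analytic in $(x,t)$. The function $D^nf$ has a symbol $k^n+O(k^{n-1})$. By lemma \ref{l:van}, the $D^nf$ with $n\ge0$ form a basis of the space of all entire functions with a symbol. This space contains $\lambda f$ and $-i\partial_\lambda f$. The symbol of $\lambda f-D^pf$ is $O(k^{p-2})$, and that of $-i\partial_\lambda f$ is $k^q+O(k^{q-1})$. So there are unique operators \eqref{e:PQ} with
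\[
Qf=\lambda f,\qquad Pf=-i\partial_\lambda f .
\]
These equations give $[P,Q]f=if$, hence $[P,Q]=i$. The map $v\mapsto f(v)$ identifies $V$ with the solution space. By \eqref{e:symbol} the pair has the given times and the given Stokes structure.

Conversely, take any global pair with these data. Evaluation of the solutions at $(x,\lambda)$ is an entire function of $\lambda$ with values in $V^\vee$. Up to a constant factor its symbol is $1+O(k^{-1})$. So it is a multiple of $f$, and the pair is the one just constructed.

The adjoint pair has the same times by lemma \ref{l:adj}. Comparing \eqref{e:perp} with (P1), we see that its Stokes structure is isomorphic to the given one. By uniqueness, $(P^*,Q^*)=(P,Q)$.
\end{proof}

\section{Growth of global solutions}\label{c5}

Commuting operators with $P^p=Q^q$ were studied by Burchnall and Chaundy \cite{BC}. We need to know that the nontrivial ones cannot be both real and global.

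\begin{lemma}\label{l:rigid}
Let $(P,Q)$ be a global real pair with $\hbar=0$ and $\det(\mu-A)=\mu^p-\lambda^q$. Then $Q=D^p$ and $P=D^q$.
\end{lemma}

\begin{proof}
For $k\neq0$ the matrix $A(x,k^p)$ has the simple eigenvalue $k^q$. Choose an eigenvector at $x=0$ whose entries are polynomials in $k$ without a common zero. Let $\psi(x,k)$ be the solution of $Q\psi=k^p\psi$ with this initial vector. It is entire in $k$, it is not zero for any $k$, and $P\psi=k^q\psi$. For large $|k|$ the eigenvector of $A(x,k^p)$ is given by the series $r$ from the proof of lemma \ref{l:ode}, which converges for $\hbar=0$. So $D\psi/\psi=k+O(k^{-1})$, locally uniformly in $x$, and
\[
e^{-ikx}\psi(x,k)=\psi(0,k)\bigl(1+O(k^{-1})\bigr).
\]
The left hand side is therefore a polynomial in $k$. After scaling, $\psi=Be^{ikx}$ for a monic differential operator $B$ on $\R$, say of order $n$. We have $QB=BD^p$ and $PB=BD^q$.

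As $Q^*=Q$, the operator $B^*B$ commutes with $D^p$. So $B^*B=b(D)$ for a monic polynomial $b$ of degree $2n$. Let $k^p=l^p\ne0$. The rule \eqref{e:prod}, applied to $QB=BD^p$, gives
\[
J\bigl(\psi(\cdot,k),\psi(\cdot,\ov l)\bigr)=J_{D^p}\bigl(e^{ikx},\,b(\ov l)e^{i\ov lx}\bigr).
\]
The $p$ functions $\psi(\cdot,k)$ have different eigenvalues under $P$, so they span the kernel of $Q-l^p$. Since $J$ is nondegenerate, $b(\ov l)\ne0$. Thus $B^*B=D^{2n}$.

Let $g$ be a polynomial of degree less than $n$, and let $\chi$ be a test function equal to $1$ near zero. For $T\to\infty$,
\[
\|B(\chi(x/T)g)\|^2_{L^2}=\|D^n(\chi(x/T)g)\|^2_{L^2}=O(T^{-1}).
\]
So $Bg=0$ for all these $g$. This gives $B=D^n$, and the claim follows.
\end{proof}

\begin{proposition}\label{p:growth}
For a global real string pair, every polynomial of weight $w$ in the $u_j$, the $v_j$ and their derivatives is $O(|x|^{w/(N-1)})$ as $x\to\pm\infty$.
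\end{proposition}

\begin{proof}
Write
\[
\det(\mu-A)=\mu^p-\lambda^q+\sum H_{mn}(x)\lambda^m\mu^n .
\]
The coefficient $H_{mn}$ has the weight $pq-pm-qn>0$. Let $\rho(x)$ be the maximum of $1$ and the numbers $|a|^{1/w}$, where $a$ is an entry of $\mathbf a(x)$ of weight $w$. Define $\sigma(x)$ in the same way from the $H_{mn}$. The commutator in \eqref{e:lax} does not change the characteristic polynomial. So a coefficient $H$ of weight $w$ is constant if $w<N-1$, and otherwise
\begin{equation}\label{e:slow}
|H'|\le C\rho^{\,w+1-N}.
\end{equation}

We claim that $\rho/\sigma$ is bounded. Suppose that $\rho(x_n)/\sigma(x_n)\to\infty$. Let $y_n$ maximize $(1-|y-x_n|)\rho(y)$ on $|y-x_n|\le1$. Call the maximum $M_n$ and put $\rho_n=\rho(y_n)$. Then $\rho_n\ge M_n\ge\rho(x_n)\to\infty$. Moreover $\rho\le\rho_n$ between $x_n$ and $y_n$, and $\rho(y)\le2\rho_n$ for $|y-y_n|\le M_n/(2\rho_n)$. By \eqref{e:slow}, each $H$ of weight $w$ is $o(\rho_n^w)$ on the latter interval.

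Rescale around $y_n$ by the factor $\rho_n$. We obtain real pairs with parameter $\rho_n^{-N}$ on the intervals $[-M_n/2,M_n/2]$, and their tuples $\mathbf a$ are uniformly bounded. By lemma \ref{l:ode} a subsequence converges, locally with all derivatives. The limit is a global real pair with $\hbar=0$. All its $H_{mn}$ vanish, and $\mathbf a(0)\neq0$. This contradicts lemma \ref{l:rigid}.

Let $\Sigma(X)$ be the maximum of $\sigma$ on $[-X,X]$. By the claim and \eqref{e:slow}, we have $|H|\le C+CX\,\Sigma(X)^{w+1-N}$ on this interval. Applying this to a coefficient for which the maximum is attained, we get $\Sigma(X)^{N-1}\le C(1+X)$. So $\rho=O(|x|^{1/(N-1)})$, and lemma \ref{l:ode} completes the proof.
\end{proof}

\section{From global solutions to polarizations}\label{c6}

In this chapter $(P,Q)$ is a global real string pair and $\Im\lambda>0$. We use Weyl's method of nested discs, as in \cite{Ko}. For a solution of $Q\psi=\lambda\psi$, write $J_x$ for the value of $J(\psi,\psi)$ at $x$. Then
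\begin{equation}\label{e:mono}
\frac{d}{dx}J_x=-2\Im\lambda\cdot|\psi(x)|^2 .
\end{equation}
Let $W_\pm(\lambda)$ be the space of solutions which, with all derivatives, decrease faster than any power of $|x|$ as $x\to\pm\infty$.

\begin{lemma}\label{l:weyl}
A solution lies in $W_\pm(\lambda)$ if and only if $\pm J_x\ge0$ for all $x$. The spaces $W_+(\lambda)$ and $W_-(\lambda)$ are complementary, have the dimensions $p_+$ and $p_-$, and depend holomorphically on $\lambda$. The decrease is locally uniform in $\lambda$.
\end{lemma}

\begin{proof}
We treat $W_+$. If $\psi\in W_+$, then $J_x\to0$, so $J_x\ge0$ by \eqref{e:mono}. For the converse put $\ell=x^{-1/(N-1)}$ for large $x$. By proposition \ref{p:growth}, rescaling $[x-\ell,x+\ell]$ to $[-1,1]$ turns $Q-\lambda$ into a monic operator whose coefficients are bounded with all derivatives. Hence
\begin{equation}\label{e:interior}
|D^m\psi(x)|^2\le C_m\,\ell^{-2m-1}\int_{x-\ell}^{x+\ell}|\psi|^2 .
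\end{equation}
With \eqref{e:J} and \eqref{e:mono} we obtain
\[
J_{x+\ell}\le J_x\le C\ell^{-p}\,(J_{x-\ell}-J_{x+\ell}).
\]
So $J_{x+\ell}\le(1+c\,\ell^p)^{-1}J_{x-\ell}$ for some $c>0$. Apply this to consecutive intervals. The sum of the $\ell^p$ up to the point $X$ is comparable to $\int^X\ell^{p-1}dx$, that is, to $X^{q/(N-1)}$. If $J_x\ge0$ everywhere, it follows that $J_X=O(\exp(-cX^{q/(N-1)}))$. Now \eqref{e:mono} and \eqref{e:interior} show that $\psi\in W_+$. All constants are locally uniform in $\lambda$.

Since $J$ has signature $(p_+,p_-)$, we have $\dim W_+\le p_+$. For $X>0$ choose a subspace of dimension $p_+$ of the jets at $X$ on which $J$ is positive. The solutions with these jets form a space $W^X(\lambda)$ which is holomorphic in $\lambda$. By \eqref{e:mono}, $J_x$ is nonnegative on it for $x\le X$. Any limit point of $W^X(\lambda)$ for $X\to\infty$ is thus contained in $W_+(\lambda)$, and so equals it. Fix an orthogonal splitting of the jets at $0$ into a positive and a negative part. Then the $W^X(\lambda)$ are graphs of contractions, so the limit is holomorphic by Montel's theorem.

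Finally, a solution in $W_+\cap W_-$ has $J_x=0$ for all $x$, and it vanishes by \eqref{e:mono}.
\end{proof}

\begin{proof}[Proof of theorem \ref{t:main}]
In view of proposition \ref{p:construct}, it remains to polarize the Stokes structure of a global real pair. We take the form $h$ of lemma \ref{l:adj}. It satisfies (P1) by \eqref{e:perp}.

Let $\psi(\cdot,\lambda)$ be a local holomorphic section of $W_\pm$. Then $\partial_\lambda\psi$ decreases rapidly at $\pm\infty$ by Cauchy's estimate, and $P\psi$ does so by proposition \ref{p:growth}. As $P+i\partial_\lambda$ commutes with $Q-\lambda$, the function $(P+i\partial_\lambda)\psi$ is again a section of $W_\pm$. So $W_\pm$ is a flat subbundle for the system \eqref{e:sys}. In other words, there is a decomposition $V=V_+\oplus V_-$ such that $W_\pm(\lambda)=\{\Psi(\cdot,\lambda):\Psi\in V_\pm\}$ on the whole upper half plane. Letting $\lambda$ tend to a real number gives (P3).

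Let $\zeta$ be noncritical with $\Im\zeta>0$, and let $\Psi\ne0$ have the leading sheet $\kappa$. Along the ray we have $D^a\Psi=k^a\Psi\,(1+o(1))$. By \eqref{e:J},
\[
J\bigl(\Psi(\cdot,\lambda),\Psi(\cdot,\lambda)\bigr)=|\Psi|^2|k|^{p-1}\Bigl(\frac{\Im\zeta}{\Im\kappa}+o(1)\Bigr).
\]
So the leading sheets of the elements of $V_+$ are upper, and those of $V_-$ are lower. The elements of a subspace of dimension $m$ have exactly $m$ different leading sheets. Hence every upper sheet occurs in $V_+$ and every lower sheet occurs in $V_-$. This is (P2).
\end{proof}

\section{Existence of polarized Stokes structures}\label{c7}

We call the type $(p,q)$ \emph{exceptional} if $p$ is even and $q\equiv-1$ or $p+1\bmod2p$.

\begin{lemma}\label{l:arith}
For even $p$, the type is exceptional if and only if $s(\kappa)>0$ for all upper sheets over $\zeta=-1$.
\end{lemma}

\begin{proof}
The map $\kappa\mapsto\kappa^N$ permutes the sheets over $-1$. The condition says that it preserves the set $U$ of upper sheets. A geometric sum gives $\sum_{\kappa\in U}\kappa^n=i/\sin(\pi n/p)$ for odd $n$. So the condition implies $\sin(\pi N/p)=\sin(\pi/p)$, that is, $N\equiv1$ or $p-1\bmod2p$. Conversely, in these two cases $\kappa^N=\kappa$ or $\kappa^N=-\ov\kappa$, and $U$ is preserved.
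\end{proof}

The upper sheets alone define the notion of a Stokes structure on a space of dimension $p_+$ over the open upper half circle, and similarly for the lower sheets. The next lemma is the first place where we need $q>p$.

\begin{lemma}\label{l:gallery}
For such a structure, the flags near $\zeta=1$ and near $\zeta=-1$ can be prescribed arbitrarily.
\end{lemma}

\begin{proof}
The crossings give a word in adjacent transpositions. We need a chain of flags in which consecutive members differ exactly in the step given by the corresponding letter. Along the half circle the points $\kappa^N$ rotate by the angle $\pi N/p>2\pi$. During a rotation by $\pi$, any two sheets cross exactly once. So the word begins with two reduced words for the longest permutation. Two opposite flags can be joined by a chain of the type of any such reduced word, using a basis which splits both. Starting from the last flag, go backwards in any way to the end of the second reduced word. Then insert a flag which is opposite both to the flag reached and to the first flag.
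\end{proof}

\begin{theorem}\label{t:exist}
Let $t\in\R^{N-1}$. A global real string pair of type $(p,q)$ with times $t$ exists if and only if the type is not exceptional.
\end{theorem}

\begin{proof}
By theorem \ref{t:main} we have to decide whether there is a polarized Stokes structure.

\smallskip\noindent
\textbf{Step 1.} Suppose that the type is exceptional and that there is one. By lemma \ref{l:arith} and (P2), $V_+=F_{p/2}(\zeta)$ for $\zeta$ just above $-1$. The step $p/2$ is not a crossing step at $-1$. So (P1) gives $V_+=V_+^\perp$, which contradicts lemma \ref{l:pol}.

\smallskip\noindent
\textbf{Step 2.} From now on the type is not exceptional. Let $R$ and $R'$ be isotropic spaces of dimension $p_+-1$ which $h$ puts in duality. Let $e$ and $e'$ be orthogonal to them and to each other, with $h(e,e)=1$ and $h(e',e')=-1$. Put $V_+=R\oplus\C e$ and
\[
V_-=R'\quad(p\text{ odd}),\qquad V_-=R'\oplus\C(e+e')\quad(p\text{ even}).
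\]
Then $V=V_+\oplus V_-$ has dimension $p$, the form $h$ is nondegenerate on it, and (P3) holds.

\smallskip\noindent
\textbf{Step 3.} For $\zeta=\pm1$ we choose a basis $(v_\kappa)$ of $V$ such that $h(v_\kappa,v_{\kappa'})\ne0$ exactly for $\kappa'=\ov\kappa$. Such a basis defines flags on both sides of $\zeta$ which satisfy (P1). We arrange that the flag on the upper side satisfies (P2).

Suppose first that $p$ is odd or that $\zeta=1$. There are $p_+-1$ nonreal upper sheets. We attach a basis of $R$ to them, and the dual basis of $R'$ to their conjugates. The real upper sheet gets the vector $e$. If $p$ is even, the sheet $-1$ gets $e'$. On the upper side of $\zeta=1$ we may replace $e'$ by $e+e'$ without changing the flag. So (P2) holds.

Now let $p$ be even and $\zeta=-1$. The isotropic space $Z=R\oplus\C(e-e')$ is dual to $V_-$. We attach a basis of $Z$ to the upper sheets, in such a way that $v_\kappa\in R$ whenever $s(\kappa)>0$. This is possible by lemma \ref{l:arith}. The conjugate sheets get the dual basis of $V_-$. The vector $e+e'$ is orthogonal to $R$. So it is a combination of basis vectors of lower sheets with $s>0$. We may therefore add multiples of $e+e'$ to the $v_\kappa$ with $s(\kappa)<0$ without changing the flags. This moves the vectors of all upper sheets into $V_+$, and (P2) holds again.

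\smallskip\noindent
\textbf{Step 4.} Step 3 gives flags in $V_+$ and in $V_-$ at both ends of the upper half circle. We join them by lemma \ref{l:gallery}. The unions of adapted bases of $V_+$ and $V_-$ define flags in $V$ over the upper half circle which satisfy (P2). Over the lower half circle we define the flags by (P1). The $h$-dual bases are adapted there. The result is a polarized Stokes structure.
\end{proof}

\begin{proposition}\label{p:sym}
Suppose that the type is not exceptional, that $N$ is odd, and that $t_j=0$ for even $j$. Then the pair in theorem \ref{t:exist} can be chosen such that $\ov Q=(-1)^pQ$ and $\ov P=(-1)^qP$.
\end{proposition}

\begin{proof}
The operators $(-1)^q\ov P$ and $(-1)^p\ov Q$ form a global real string pair with the solutions $\ov{\Psi(x,(-1)^p\ov\lambda)}$. Its phase is $-\theta(-k)=\theta(k)$. By theorem \ref{t:main} it suffices to find a polarized Stokes structure and an antilinear involution $\tau$ of $V$ with
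\[
\tau F_\bullet(\zeta)=F_\bullet((-1)^p\ov\zeta).
\]
We refine the construction above. Fix dual bases $(r_j)$ of $R$ and $(r_j')$ of $R'$.

For odd $p$, let $\tau$ fix $r_j$, $r'_j$ and $e$. The map $\kappa\mapsto-\ov\kappa$ permutes the sheets over $\zeta=i$ and preserves $s$ and the labels. Choose bases of $V_\pm$ with $\tau v_\kappa=v_{-\ov\kappa}$ as adapted bases at $i$. Between $1$ and $i$ the points $\kappa^N$ rotate by more than $\pi$. So the word of crossings begins with one reduced word for the longest permutation. Go backwards from $i$ to the end of this word. The automorphisms of $V_\pm$ which commute with $\tau$ are Zariski dense in $GL(V_\pm)$. After applying a generic one to all these choices, the flag reached is opposite to the flag at $1$, and the chain can be completed. Between $i$ and $-1$ we define the flags by $\tau$, and over the lower half circle by (P1).

For even $p$, put $\tau r_j=r_j$, $\tau r_j'=-r_j'$ and $\tau e=e'$. Then $\omega(v,w)=h(v,\tau w)$ is a symplectic form for which $V_+$ and $V_-$ are Lagrangian. Given (P1), the required symmetry means that all flags are self-dual for $\omega$. The spaces $R$ and $Z$ are stable under $\tau$. So in step 3 we can choose the bases such that $\tau v_\kappa$ is a multiple of $v_{-\ov\kappa}$. Then the flags near $\pm1$ are self-dual. The map $\kappa\mapsto-\kappa$ exchanges the labels and the sign of $s$. In step 4 we may therefore take for the flags in $V_-$ the $\omega$-annihilators of the flags in $V_+$. Then all flags are self-dual.
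\end{proof}

\section{The Ising case and further remarks}\label{c8}

For small types the correspondence can be made explicit.

\begin{proposition}\label{p:ising}
For any real times, the global real string pairs of type $(3,4)$ are in bijection with the set
\[
\{(y,z)\in\R\times\C:\ 2y+|z|^2\le0\}.
\]
\end{proposition}

\begin{proof}
Here $N=7$, $\dim V_+=2$ and $\dim V_-=1$. The directions $\pm1$ are not critical, and over both of them the lower sheet has the smallest value of $s$. So $F_2(\pm1)=V_+$, and $F_1(\pm1)$ is the isotropic line $R=V_+^\perp$. The two upper sheets cross at $\arg\zeta=\pi/14$, $\pi/2$ and $13\pi/14$. A polarized structure is therefore given by $R$, by two different lines $L_1,L_2\ne R$ in $R^\perp$, and by a nonpositive line $V_-\not\subset R^\perp$.

The Stokes structure determines these data up to a positive factor of $h$. Indeed, $V_-=F_1(\zeta)$ wherever the lower sheet has the largest value of $s$. Two forms which satisfy (P1) differ by an automorphism of the Stokes structure. Such an automorphism is a scalar, by the uniqueness of $f$ in the proof of proposition \ref{p:construct}.

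Choose coordinates with $h(\xi,\xi)=2\Re(\xi_1\ov{\xi_3})+|\xi_2|^2$ and $R=\C(1,0,0)$. The isometries which preserve $R$ act on the lines $\C(l,1,0)$ through all affine transformations of $l$. So we can take $L_1=\C(i,1,0)$ and $L_2=\C(-i,1,0)$. Write $V_-=\C(y,z,1)$. The remaining freedom is the addition of an imaginary number to $y$, and we use it to make $y$ real.
\end{proof}

\noindent\textbf{Remarks:}
\begin{enumerate}
\item For a global real pair, $Q$ is essentially self-adjoint on $C_c^\infty(\R)$. By \eqref{e:interior}, a square integrable solution with $\Im\lambda>0$ has $\int|J_x|\,(1+|x|)^{-(p-1)/(N-1)}dx<\infty$. So the monotone function $J_x$ tends to zero at both ends, and the solution vanishes. The case $\Im\lambda<0$ is the same.

\item One may also call a pair real if $i^pQ$ and $i^qP$ have real coefficients, without asking for self-adjointness. For $p\ge3$ this is a different condition. Proposition \ref{p:sym} gives global solutions which satisfy both. Our classification and our nonexistence statement concern the self-adjoint solutions only.

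\item Proposition \ref{p:growth} bounds the solutions but does not give their asymptotics for $x\to\pm\infty$. We do not treat these asymptotics here, nor the question which of the solutions arise as scaling limits of matrix models.
\end{enumerate}

\begin{thebibliography}{BDKS}

\bibitem[BDKS]{BDKS} E.~Br\'ezin, M.~R. Douglas, V.~Kazakov and S.~H. Shenker, \emph{The Ising model coupled to 2D gravity. A nonperturbative analysis}, Phys. Lett. B \textbf{237} (1990), 43--46.

\bibitem[BMP]{BMP} E.~Br\'ezin, E.~Marinari and G.~Parisi, \emph{A non-perturbative ambiguity free solution of a string model}, Phys. Lett. B \textbf{242} (1990), 35--38.

\bibitem[BC]{BC} J.~L. Burchnall and T.~W. Chaundy, \emph{Commutative ordinary differential operators II. The identity $P^n=Q^m$}, Proc. Roy. Soc. London A \textbf{134} (1931), 471--485.

\bibitem[Cl]{Cl} T.~Claeys, \emph{Pole-free solutions of the first Painlev\'e hierarchy and non-generic critical behavior for the KdV equation}, Physica D \textbf{241} (2012), 2226--2236.

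\bibitem[CV]{CV} T.~Claeys and M.~Vanlessen, \emph{The existence of a real pole-free solution of the fourth order analogue of the Painlev\'e I equation}, Nonlinearity \textbf{20} (2007), 1163--1184.

\bibitem[CGM]{CGM} \v C.~Crnkovi\'c, P.~Ginsparg and G.~Moore, \emph{The Ising model, the Yang--Lee edge singularity, and 2D quantum gravity}, Phys. Lett. B \textbf{237} (1990), 196--201.

\bibitem[Do]{Do} M.~R. Douglas, \emph{Strings in less than one dimension and the generalized KdV hierarchies}, Phys. Lett. B \textbf{238} (1990), 176--180.

\bibitem[Du]{Du} B.~Dubrovin, \emph{On Hamiltonian perturbations of hyperbolic systems of conservation laws II: universality of critical behaviour}, Comm. Math. Phys. \textbf{267} (2006), 117--139.

\bibitem[DHL]{DHL} M.~Duits, N.~Hayford and S.-Y. Lee, \emph{The Ising model coupled to 2D gravity: critical partition function}, preprint, arXiv:2606.27125.

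\bibitem[Ha]{Ha} N.~Hayford, \emph{The Ising model coupled to 2D gravity: higher-order Painlev\'e equations/the $(3,4)$ string equation}, preprint, 2024.

\bibitem[JMU]{JMU} M.~Jimbo, T.~Miwa and K.~Ueno, \emph{Monodromy preserving deformation of linear ordinary differential equations with rational coefficients I}, Physica D \textbf{2} (1981), 306--352.

\bibitem[Ko]{Ko} K.~Kodaira, \emph{On ordinary differential equations of any even order and the corresponding eigenfunction expansions}, Amer. J. Math. \textbf{72} (1950), 502--544.

\bibitem[Ma]{Ma} B.~Malgrange, \emph{Sur les d\'eformations isomonodromiques II. Singularit\'es irr\'eguli\`eres}, Mathematics and physics (Paris, 1979/1982), Progr. Math., vol.~37, Birkh\"auser, 1983, pp.~427--438.

\bibitem[Mo]{Mo} G.~Moore, \emph{Geometry of the string equations}, Comm. Math. Phys. \textbf{133} (1990), 261--304.

\bibitem[PQS]{PQS} P.~Pol\'a\v cik, P.~Quittner and Ph.~Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems I}, Duke Math. J. \textbf{139} (2007), 555--579.

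\bibitem[Sa]{Sa} C.~Sabbah, \emph{Isomonodromic deformations and Frobenius manifolds}, Universitext, Springer, 2007.

\bibitem[Sc]{Sc} A.~Schwarz, \emph{On solutions to the string equation}, Modern Phys. Lett. A \textbf{6} (1991), 2713--2725.

\bibitem[Si]{Si} Y.~Sibuya, \emph{Linear differential equations in the complex domain: problems of analytic continuation}, Transl. Math. Monogr., vol.~82, Amer. Math. Soc., 1990.

\bibitem[Wa]{Wa} W.~Wasow, \emph{Asymptotic expansions for ordinary differential equations}, Interscience, 1965.

\bibitem[Zh]{Zh} X.~Zhou, \emph{The Riemann--Hilbert problem and inverse scattering}, SIAM J. Math. Anal. \textbf{20} (1989), 966--986.

\end{thebibliography}

\end{document}
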